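# Algebraic local models for the stack of $(\varphi,\Gamma)$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finite extension of $\mathbb Q_p$ and let $G$ be a linear algebraic group over $\overline{\mathbb Q}_p$. We give explicit polynomial equations for the formal neighbourhood of every classical point of the stack of $G$-valued $(\varphi,\Gamma)$-modules over the Robba ring of $K$. The point need not be generic, trianguline or de Rham. We also show that deformation rings of semisimple $p$-adic representations of $G_K$ are completed quadratic cones.

## Introduction

The categorical $p$-adic local Langlands programme of Emerton, Gee and Hellmann [EGH] predicts that locally analytic representations of $GL_n(K)$ give rise to coherent sheaves on the stack of $(\varphi,\Gamma)$-modules over the Robba ring. To compute with such sheaves one needs local equations for the stack. Mikami [Mik] has recently proved that it is a rigid analytic Artin stack for every linear algebraic group, and a normal local complete intersection for $GL_n$. His charts are cut out by convergent power series. The aim of this paper is to replace these power series, formally at each point, by explicit polynomials.

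Algebraic local models are known under hypotheses on the point. Breuil, Hellmann and Schraen [BHS] constructed one for the trianguline variety at generic points of integral regular weight, using the map that sends a $(\varphi,\Gamma)$-module to its Fontaine operator and its Hodge filtration. Their construction has been extended to non-regular and non-integral weights [Wu1, Wu2], to generic potentially crystalline points [BD], to certain semistable points [He] and to reductive groups [CMQ]. On the whole stack this map is not smooth, although Wu [Wu3] has shown that it is flat for $GL_2(\mathbb Q_p)$. This leaves the following question.

**Question.** Does the stack have an algebraic local model at an arbitrary point, and what are its equations?

Put $k=\overline{\mathbb Q}_p$ and $d=[K:\mathbb Q_p]$. Let $G$ be a linear algebraic group over $k$, not necessarily connected or reductive, with Lie algebra $\mathfrak g$. We write $\mathrm{Def}_x$ for the groupoid of deformations of an object $x$ to finite-dimensional local $k$-algebras, and $[Y/Z]^\wedge_y$ for the formal neighbourhood of a point $y$ in a quotient stack.

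We begin with the easier case of Galois representations. For $\rho:G_K\to G(k)$ continuous, let $\rho^{\rm ss}$ be the composite of $\rho$ with the projection of the Zariski closure of its image onto a Levi factor.

**Theorem A.** *Let $Z\subset G$ be the centraliser of $\rho^{\rm ss}$ and let*
$$Q=\{z\in H^1(G_K,\operatorname{ad}\rho^{\rm ss}) : [z\cup z]=0\}.$$
*Then $\mathrm{Def}_\rho\simeq[Q/Z]^\wedge_{z_0}$ for some $z_0\in Q(k)$. If $\rho=\rho^{\rm ss}$, then $z_0=0$.*

This is the analogue for $\ell=p$ of the theorem of Goldman and Millson on Kähler groups [GM] and of its $\ell$-adic version due to Pridham [Pri]. The general presentations of Galois deformation rings in [WE] involve higher products of every order.

Now let $x$ be any $G$-valued $(\varphi,\Gamma)$-module, and let $t$ be Fontaine's period. We attach the following data to $x$; they are constructed in §6.1.

- The simple constituents of $x[1/t]$ and the cyclotomic character generate a semisimple tensor category. Its group $R$ is reductive, and comes with a character $\chi$ and a homomorphism $R\to G$. Let $Z\subset G$ be the centraliser of $R$, and let $\mathrm{pr}_\chi:\mathfrak g\to\mathfrak g^\chi$ be the projection to the $\chi$-isotypic part.
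- For each embedding $\tau:K\to k$, the Sen weights modulo $\mathbb Z$ define a diagonalisable subgroup $T_\tau\subset R$. Let $H_\tau\subset G$ be its centraliser, and let $P_\tau\subset H_\tau$ be the stabiliser of the Hodge filtration.
- The Fontaine operator on semisimple objects is a nilpotent element $e_\tau\in\operatorname{Lie}R$. Let $f_\tau$ be the opposite element of an $\mathfrak{sl}_2$-triple centralising $T_\tau$. Then $e_\tau+\mathfrak h_\tau^{f_\tau}$ is the Slodowy slice in $\mathfrak h_\tau$.
- The $R$-module $\mathfrak g$ corresponds to a $B_e$-representation of $G_K$. Let $H^1_!(\mathfrak g)$ be the space of its cohomology classes that vanish over $B_{\rm dR}$.

Our main result answers the Question.

**Theorem B.** *Let $Y$ be the closed subscheme of*
$$H^1_!(\mathfrak g)\times\prod_\tau\Big((e_\tau+\mathfrak h_\tau^{f_\tau})\times H_\tau/P_\tau\Big)$$
*of points $(z,(\nu_\tau,h_\tau P_\tau)_\tau)$ satisfying*
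$$\operatorname{Ad}(h_\tau^{-1})\nu_\tau\in\mathfrak p_\tau\ \text{ for all }\tau,\qquad q(z)=\sum_\tau\mathrm{pr}_\chi(\nu_\tau),$$
*where $q:H^1_!(\mathfrak g)\to\mathfrak g^\chi$ is the quadratic map (6.3). Then $\mathrm{Def}_x\simeq[Y/Z]^\wedge_y$ for some $y\in Y(k)$. Under this equivalence $\nu_\tau$ is the Fontaine operator of the deformation, up to a non-zero constant, and $h_\tau P_\tau$ is its Hodge filtration.*

By the last sentence, the model also describes the Hodge–Tate and de Rham loci. When $G$ is a Borel or parabolic subgroup of $GL_n$, it describes the stacks of triangulated or filtered $(\varphi,\Gamma)$-modules, with no condition on the graded pieces. In §7 we deduce two more concrete statements.

**Corollary C.** *If $x$ is de Rham, then*
$$Y\cong\Big\{(a,N,(\nu_\tau,g_\tau P_\tau)_\tau)\in\mathfrak g^R\times\mathfrak g^\chi\times\prod_\tau (G\times^{P_\tau}\mathfrak p_\tau)\ :\ [a,N]=\sum_\tau\mathrm{pr}_\chi(\nu_\tau)\Big\}.$$

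**Corollary D.** *For given $n$ and $d$ there is a finite list of algebraic stacks of finite type over $\mathbb Q$ with the following property. For every prime $p$, every $K$ of degree $d$ and every $(\varphi,\Gamma)$-module $x$ of rank $n$, the groupoid $\mathrm{Def}_x$ is the formal neighbourhood of a $k$-point of a stack in the list.*

The proof of Theorem B has three steps. First we invert $t$, which kills $H^2$, and we treat the lattice at $t=0$ separately, by equations on a flag variety. Fruttidoro [Fru] uses this technique for triangulated modules, and the description of lattices comes from [Fon1, BHS, Wu2]. It follows that the Tannakian group obtained after inverting $t$ has a free pro-unipotent radical.

Next we show that the components of the Fontaine operators can be taken among the free generators, with a single exception. Tate duality forces the exceptional component to have non-degenerate quadratic part in the remaining generators.

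Finally we remove all its higher terms, by changing those generators and conjugating the Fontaine operators at the same time. Normalising one relation by successive changes of generators is classical in the theory of Demushkin groups [Lab], and this alone suffices for Theorem A. The use of presentations of pro-unipotent radicals follows Hain and Matsumoto [Hai, HaM]. The equivalences we obtain are formal and depend on choices.

**Structure of the paper:** Sections 1 and 2 recall what we need about $(\varphi,\Gamma)$-modules and pro-algebraic groups. Section 3 reduces both theorems to problems on free Lie algebras, and section 4 proves Theorem A. Section 5 contains the additional tools for Theorem B, which is proved in section 6. Section 7 proves the corollaries.

## 1. Preliminaries on $(\varphi,\Gamma)$-modules

Throughout, $A$ denotes a finite-dimensional local $k$-algebra. Objects with coefficients in $k$ or $A$ are understood to be defined over some finite extension $L\subset k$ of $\mathbb Q_p$, and we pass to the limit over $L$.

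### 1.1. $B$-pairs

A *$B$-pair over $A$* is a pair $W=(M,W^+)$. Here $M$ is a finite free $B_e\otimes A$-module with a continuous semilinear action of $G_K$, and $W^+$ is a stable finite free $B_{\rm dR}^+\otimes A$-lattice in $M_{\rm dR}=B_{\rm dR}\otimes_{B_e}M$.

By [Ber, Théorème 2.2.7], there is an exact tensor equivalence between $(\varphi,\Gamma)$-modules $D$ over the Robba ring and $B$-pairs, under which $M$ depends only on $D[1/t]$. For coefficients see [Nak1, Nak2]. We work with $B$-pairs from now on.

The modules $M$ with coefficients in $k$ form a rigid tensor category $\mathcal C$ with $\operatorname{End}(1)=k$. It is abelian by [Fon2, Proposition 3.1]. We write $\chi$ for the object $B_e(1)$. It has infinite order, since $B_e(m)^{G_K}=0$ for $m\ne0$.

**Definition 1.1.** A *$G$-valued $(\varphi,\Gamma)$-module over $A$* is an exact $k$-linear tensor functor from $\operatorname{Rep}G$ to $B$-pairs over $A$. If $x$ is one over $k$, then $\mathrm{Def}_x(A)$ is the groupoid of those over $A$ equipped with an isomorphism between their reduction and $x$.

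For an algebraic group $Z$ we put $\widehat Z(A)=\ker(Z(A)\to Z(k))$. If $Z$ acts on $Y$ and $y\in Y(k)$, then $[Y/Z]^\wedge_y(A)$ is the quotient groupoid of the set of lifts of $y$ to $Y(A)$ by $\widehat Z(A)$.

### 1.2. Cohomology

The following is due to Liu [Liu]. For the formulation with $B$-pairs see [Nak1, §2.1] and [Nak2, §2.1 and Appendix].

**Theorem 1.2.** *A $B$-pair $W=(M,W^+)$ over $k$ has finite-dimensional cohomology groups $H^i(W)$, $0\le i\le2$, which form a $\delta$-functor. Moreover:*

1. *there is a functorial long exact sequence*
$$\cdots\to H^i(W)\to H^i(G_K,M)\oplus H^i(G_K,W^+)\to H^i(G_K,M_{\rm dR})\to H^{i+1}(W)\to\cdots;$$
2. *$\sum_i(-1)^i\dim H^i(W)=-d\operatorname{rk}W$;*
3. *$H^2(W)$ is dual to $H^0(W^\vee(1))$.*

By the theory of Tate and Sen, $t^jW^+/t^{j+1}W^+$ has no $G_K$-cohomology for all but finitely many $j$. Hence for $m\gg0$ and all $i$,
$$H^i(G_K,t^mW^+)=0,\qquad H^i(G_K,t^{-m}W^+)\xrightarrow{\sim}H^i(G_K,M_{\rm dR}).\tag{1.1}$$

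### 1.3. $B_{\rm dR}$-representations

A representation over $B_{\rm dR}\otimes k$ is a product of components indexed by the embeddings $\tau:K\to k$. Let $\mathcal L_\tau$ be the category of $\tau$-components.

Let $T$ be the diagonalisable group with character group $k/\mathbb Z$. A representation of $T\times\mathbb G_a$ is a finite-dimensional $k/\mathbb Z$-graded space $D$ with a graded nilpotent endomorphism $\nu$. By a *filtration* of $D$ we mean subspaces $\mathrm{Fil}^a\subset D_{a+\mathbb Z}$, for $a\in k$, with $\mathrm{Fil}^{a+1}\subset\mathrm{Fil}^a$, which are exhaustive and separated in each degree. With coefficients in $A$, we require the graded pieces to be free over $A$.

**Proposition 1.3.** *There is a tensor equivalence $D_\tau:\mathcal L_\tau\to\operatorname{Rep}(T\times\mathbb G_a)$. For an object with coefficients in $A$, it induces a bijection between stable free lattices and $\nu$-stable filtrations. This bijection is compatible with morphisms, tensor products and exact sequences.*

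*Proof.* Identify $k$ with $\overline K$ compatibly with $\tau$. The ring $B_{\rm dR}\otimes_{K,\tau}L$ is a product of copies of $B_{\rm dR}$ permuted transitively by $G_K$. So $\mathcal L_\tau$ is the limit over $L$ of the categories of $B_{\rm dR}$-representations of $G_L$.

For integral Sen weights we take Fontaine's functor $D_{\rm pdR}(W)=(B_{\rm dR}[\log t]\otimes W)^{G_L}$. The equivalence and the bijection are then [Fon1, Théorème 4.1] and [BHS, Propositions 3.1.1 and 3.2.1, Lemmas 3.1.4 and 3.2.2]. The comparison isomorphism identifies $\mathrm{Fil}^0(B_{\rm dR}[\log t]\otimes D_{\rm pdR}(W))$ with $B^+_{\rm dR}[\log t]\otimes W^+$, which gives the compatibilities.

In general, once $L$ contains the Sen weights, $W$ and all its stable lattices decompose canonically according to the classes of the weights modulo $\mathbb Z$; see [Fon1, §3] and [Wu2, §§5.2–5.3]. For $a\in k$ let $\eta_a=\exp(a\log\chi_{\rm cyc})$, a character of $G_L$ for $L$ large. Multiplication by $t$ identifies $D_{\rm pdR}(W(\eta_{a+1}))$ with $D_{\rm pdR}(W(\eta_a))$. We take this space as $D_\tau(W)_{a+\mathbb Z}$, and put $\mathrm{Fil}^a=\mathrm{Fil}^0D_{\rm pdR}(W(\eta_a))$. Since $\eta_a\eta_b=\eta_{a+b}$, the assertions follow from the integral case. ∎

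We call $\nu$ the *Fontaine operator*. Composing $M\mapsto M_{\rm dR}$ with $D_\tau$ gives a fibre functor on $\mathcal C$, so $\mathcal C$ is a neutral Tannakian category over $k$.

## 2. Pro-algebraic groups

Let $\mathcal T_0$ be a neutral Tannakian category over $k$ with finite-dimensional groups $\operatorname{Ext}^1$. Fix an invertible object $\chi$ and an exact tensor functor $M:\operatorname{Rep}G\to\mathcal T_0$.

By Chevalley's theorem, $\chi$ and the semisimplifications of the objects $M(V)$ generate a semisimple Tannakian subcategory. It is finitely generated, because $\operatorname{Rep}G$ is. Let $\mathcal T\subset\mathcal T_0$ consist of the objects whose simple constituents lie in this subcategory. Then $\mathcal T$ is Tannakian and closed under extensions. Choose a fibre functor and write $\mathcal T=\operatorname{Rep}\mathcal G$.

We use the following standard facts; see [HoM] for (P1), and [Hai, §5] and [HaM] for (P2) and (P3).

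**(P1)** We have $\mathcal G=U\rtimes R$, with $R$ reductive of finite type and $U$ pro-unipotent. Every homomorphism from a diagonalisable group to $\mathcal G$ is $U(k)$-conjugate to one with values in $R$.

**(P2)** Let $\mathfrak u=\operatorname{Lie}U$. A representation of $\mathcal G$ is a finite-dimensional $R$-module with a continuous, equivariant, nilpotent action of $\mathfrak u$. For a finite-dimensional $R$-module $S$ we have $H^i(\mathcal G,S)=\operatorname{Hom}_R(H_i(\mathfrak u),S)$.

**(P3)** Write $\mathbb L(-)$ for the free pro-nilpotent Lie algebra. An equivariant section of $\mathfrak u\to H_1(\mathfrak u)$ gives a surjection $\mathbb L(H_1(\mathfrak u))\to\mathfrak u$. Its kernel is the closed ideal generated by the image of an equivariant map from $H_2(\mathfrak u)$ to the commutator subalgebra. The quadratic part of this map is dual to the cup product, up to a non-zero constant.

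The group $R$ has countably many simple modules, and each has finite multiplicity in $H_1(\mathfrak u)$. Hence $\mathcal G$ is a countable inverse limit of algebraic groups along surjections. Every $\mathcal G$-torsor therefore has a $k$-point, so any two fibre functors of $\mathcal T$ over $k$ are isomorphic.

We will also use that a class in $H^2(\mathcal G,S)$ dies in some finite-dimensional representation $V\supset S$, since it dies in an injective hull. It therefore comes from $H^1(\mathcal G,V/S)$.

## 3. Strategy

We keep the notation of §2. After trivialising a $G$-torsor over $k$, the functor $M$ becomes a homomorphism $\rho:\mathcal G\to G$. Let $Z$ be the centraliser of $\rho(R)$.

Choose a finite set $\mathcal S$ of simple $R$-modules which contains $1$, $\chi$ and the constituents of $\mathfrak g$, and is stable under $S\mapsto S^\vee\otimes\chi$. An *$\mathcal S$-module* is a finite-dimensional $R$-module with constituents in $\mathcal S$. Let $E$ be the sum of the isotypic components of $H_1(\mathfrak u)$ with types in $\mathcal S$. Put
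$$\mathfrak f=\mathbb L(E),$$
regarded as a quotient of $\mathbb L(H_1(\mathfrak u))$. For every $\mathcal S$-module $S$ we have $H^1(\mathcal G,S)=\operatorname{Hom}_R(E,S)$.

A deformation of $M$ over $A$ is an exact tensor functor lifting $M$, with values in the objects of $\mathcal T_0$ that carry a flat action of $A$. These values lie in $\mathcal T$.

**Proposition 3.1.** *The groupoid $\mathrm{Def}_M(A)$ is the quotient by $\widehat Z(A)$ of the set of continuous $R$-equivariant Lie homomorphisms $\mathfrak f\to\mathfrak g\otimes A$ which lift $d\rho$ and kill the image of $H_2(\mathfrak u)$.*

*Moreover, let $E'\subset\mathfrak f$ be an $R$-submodule mapping isomorphically to $\mathfrak f^{\rm ab}$. Then every $R$-linear lift $E'\to\mathfrak g\otimes A$ of $d\rho|_{E'}$ extends uniquely to a continuous Lie homomorphism on $\mathfrak f$.*

*Proof.* As $G$ is smooth, the trivialisation of the $G$-torsor lifts to $A$. So deformations are homomorphisms $\rho_A:\mathcal G_A\to G_A$ lifting $\rho$, modulo $\widehat G(A)$. Since $H^1(R,\mathfrak g)=0$, we can conjugate $\rho_A$ so that $\rho_A|_R=\rho|_R$. The isomorphisms between such homomorphisms are given by $\widehat Z(A)$.

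By (P2), the remaining datum is a continuous, equivariant, nilpotent, $A$-linear action of $\mathfrak u$ on each $V\otimes A$, functorial in $V\in\operatorname{Rep}G$ and compatible with tensor products. Apart from the nilpotence condition, this is a continuous equivariant Lie homomorphism $\mathfrak u\to\mathfrak g\otimes A$.

Nilpotence is automatic. Refine the $\mathfrak m_A$-adic filtration of $V\otimes A$ by a flag of $V$ that $d\rho(\mathfrak u)$ strictly lowers. Every element of $\mathfrak g\otimes A$ reducing into $d\rho(\mathfrak u)$ strictly lowers the resulting finite filtration. Taking $V$ faithful, we see that sufficiently long brackets of such elements vanish. Since $\mathbb L(E')\cong\mathfrak f$, this also proves the second assertion.

Finally, an equivariant homomorphism to $\mathfrak g\otimes A$ kills the generators whose types are not in $\mathcal S$. We conclude by (P3). ∎

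So we have to choose good generators of $\mathfrak f$. The following lemma provides the inductive step.

Suppose $\mathfrak f=\mathbb L(I\oplus N')$ for finite-dimensional $R$-modules $I$ and $N'$. Give $I$ weight $1$ and $N'$ weight $2$. Let $\mathfrak f_m$ be the part of weight $m$, and let $F^m=\prod_{j\ge m}\mathfrak f_j$. Write $\mathrm{br}$ for the bracket, viewed as a linear map on tensors. For $\omega\in I\otimes I$ and a map $\iota:I\to\mathfrak f$, put
$$[\omega]_\iota=\mathrm{br}\big((\iota\otimes\iota)\omega\big).$$

**Lemma 3.2.** *Let $\omega\in(I\otimes I)^\chi$ be antisymmetric and non-degenerate, let $\iota:I\to\mathfrak f$ be the inclusion, and let $m\ge3$.*

1. *Every element of $\mathfrak f_m^\chi$ equals $\mathrm{br}(a)+\mathrm{br}(b)$ for some $a\in(I\otimes\mathfrak f_{m-1})^\chi$ and $b\in(N'\otimes\mathfrak f_{m-2})^\chi$.*
2. *For every such $a$ there is $\delta\in\operatorname{Hom}_R(I,\mathfrak f_{m-1})$ with $[\omega]_{\iota+\delta}\equiv[\omega]_\iota+\mathrm{br}(a)\pmod{F^{m+1}}$.*

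*Proof.* (1) No generator has weight $m$. By the Jacobi identity, $\mathfrak f_m$ is therefore spanned by brackets whose first entry is a generator. A surjection of $R$-modules is surjective on $\chi$-isotypic parts.

(2) By non-degeneracy, $a=2(1\otimes\delta)\omega$ for a unique linear map $\delta$. It is equivariant because $a$ and $\omega$ both have type $\chi$. By antisymmetry,
$$[\omega]_{\iota+\delta}=[\omega]_\iota+\mathrm{br}(a)+[\omega]_\delta,$$
and the last term has weight $2m-2\ge m+1$. ∎

## 4. Deformations of Galois representations

*Proof of Theorem A.* We apply §2 to the category $\mathcal T_0$ of continuous representations of $G_K$ over $k$, with $\chi=k(1)$. The image of $G_K$ in $\mathcal G$ is dense, and the composite $G_K\to R(k)\to G(k)$ is $\rho^{\rm ss}$ up to conjugation.

The maps $H^i(\mathcal G,V)\to H^i(G_K,V)$ respect cup products and connecting maps. They are bijective for $i=1$, because $\mathcal T$ is closed under extensions. By the last paragraph of §2 they are therefore injective for $i=2$.

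For $S$ simple, Tate duality shows that $H^2(G_K,S)$ vanishes unless $S=\chi$. In that case it is a line, spanned by a cup product of classes in $H^1(G_K,k)$ and $H^1(G_K,k(1))$. Hence $H_2(\mathfrak u)\cong\chi$. Let $r\in\mathfrak f^\chi$ be the image of a basis vector.

Write $r\equiv[\omega]_\iota\pmod{F^3}$, with $\omega\in(E\otimes E)^\chi$ antisymmetric and $\iota:E\to\mathfrak f$ the inclusion. Let $S,S'$ be $\mathcal S$-modules, and let $z:E\to S$ and $z':E\to S'$ be equivariant. By (P3),
$$(z\otimes z')\omega\in(S\otimes S')^\chi\cong H^2(G_K,S\otimes S')$$
is the cup product $z\cup z'$, up to a fixed non-zero constant. Taking $S'=S^\vee\otimes\chi$, Tate duality gives $(z\otimes1)\omega\neq0$ whenever $z\ne0$. The image of $\omega:E^\vee\to E$ is an $R$-submodule, so it must be all of $E$. Thus $\omega$ is non-degenerate.

Now apply Lemma 3.2 with $I=E$ and $N'=0$. If $r\equiv[\omega]_\iota\pmod{F^m}$ with $m\geq 3$, we can change $\iota$ by a map into $F^{m-1}$ so that the congruence holds modulo $F^{m+1}$. These changes converge, and in the limit $r=[\omega]_\iota$.

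By Proposition 3.1, deformations of $\rho$ are then given, modulo $\widehat Z(A)$, by the lifts
$$z\in\operatorname{Hom}_R(E,\mathfrak g)\otimes A=H^1(G_K,\operatorname{ad}\rho^{\rm ss})\otimes A$$
of $z_0=d\rho\circ\iota$ such that $[z\cup z]=0$. If $\rho=\rho^{\rm ss}$, then $\rho(U)$ is a normal unipotent subgroup of a reductive group, so $z_0=0$. ∎

**Corollary 4.1.** *Let $\rho:G_K\to GL_n(k)$ be semisimple, and put $h^i=\dim H^i(G_K,\operatorname{ad}\rho)$. The framed deformation ring of $\rho$ is the quotient of a power series ring by a regular sequence of $h^2$ quadratic forms. In particular its multiplicity is $2^{h^2}$.*

*Proof.* By Theorem A the ring is a power series ring in $n^2-h^0$ variables over $\widehat{\mathcal O}_{Q,0}$. It has dimension $n^2(1+d)$ by [BIP]. The Euler characteristic formula then gives $\dim Q=h^1-h^2$. ∎

## 5. Some preparation

### 5.1. Cohomology after inverting $t$

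For $M\in\mathcal C$ and $i=0,1$, put
$$H^i(M)=H^i(G_K,M),\qquad H^i_{\rm loc}(M)=H^i(G_K,M_{\rm dR})=\bigoplus_\tau H^i_\tau(M).$$
These are the groups $\operatorname{Ext}^i(1,-)$ in $\mathcal C$ and in the categories $\mathcal L_\tau$. By Proposition 1.3, $H^0_\tau(M)$ and $H^1_\tau(M)$ are the kernel and cokernel of $\nu$ on $D_\tau(M_{\rm dR})^T$. Let
$$\mathrm{loc}_M:H^1(M)\to H^1_{\rm loc}(M)$$
be the natural map, and let $H^1_!(M)$ be its kernel.

**Proposition 5.1.**

1. *$\dim H^1(M)=\dim H^0(M)+d\operatorname{rk}M$.*
2. *The functor $H^1$ on $\mathcal C$ preserves surjections.*
3. *$\dim\operatorname{coker}(\mathrm{loc}_M)=\dim\operatorname{Hom}_{\mathcal C}(M,\chi)$.*
4. *Each of the lines $H^1_\tau(\chi)$ maps isomorphically onto $\operatorname{coker}(\mathrm{loc}_\chi)$.*

*Proof.* Choose a stable lattice $W^+\subset M_{\rm dR}$, which exists by compactness of $G_K$, and put $W_m=(M,t^mW^+)$. Take $m\gg0$. Theorem 1.2(1) and (1.1) give
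$$H^i(W_{-m})\cong H^i(M)\qquad(i=0,1).$$
In particular $H^0$ is finite-dimensional on $\mathcal C$.

The space $H^0(W_j^\vee(1))$ is the intersection of $\operatorname{Hom}_{\mathcal C}(M,\chi)$ with the lattice $t^{-j}(W^+)^\vee(1)$. It vanishes for $j\ll0$ and equals $\operatorname{Hom}_{\mathcal C}(M,\chi)$ for $j\gg0$. By duality,
$$H^2(W_{-m})=0,\qquad\dim H^2(W_m)=\dim\operatorname{Hom}_{\mathcal C}(M,\chi).$$

Now (1) follows from the Euler characteristic formula for $W_{-m}$. For (2), give a subobject of $M$ and the corresponding quotient the induced lattices. After multiplying the lattices by $t^{-m}$, the subobject has no $H^2$, and the long exact sequence gives the claim.

For (3), the map $H^2(W_m)\to H^2(G_K,M)$ is zero, because it factors through $H^2(W_{-m})$. So Theorem 1.2(1) and (1.1) identify $\operatorname{coker}(\mathrm{loc}_M)$ with $H^2(W_m)$.

For (4), the map $\mathrm{loc}_\chi$ is defined over $\mathbb Q_p$, where its target is a one-dimensional $K$-vector space. By (3), its image is the kernel of a non-zero $\mathbb Q_p$-linear form on $K$. Such a form is $u\mapsto\operatorname{tr}_{K/\mathbb Q_p}(cu)$ with $c\ne0$. After extension of scalars, its $\tau$-component is $\tau(c)\ne0$. ∎

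Since $H^0_{\rm loc}(M)$ and $H^1_{\rm loc}(M)$ have the same dimension, we obtain
$$\dim H^1_!(M)=d\operatorname{rk}M-\dim H^0_{\rm loc}(M)+\dim H^0(M)+\dim\operatorname{Hom}_{\mathcal C}(M,\chi).\tag{5.1}$$

### 5.2. Filtrations with $G$-structure

Let $\theta:T\to G$ be a homomorphism with centraliser $H$. It grades every $V\in\operatorname{Rep}G$ by $k/\mathbb Z$. A *$G$-filtration over $A$* is a filtration of each $V\otimes A$, in the sense of §1.3, which is functorial, exact and compatible with tensor products. Fix a $G$-filtration $\mathrm{Fil}$ over $k$, and let $P\subset H$ be its stabiliser.

The next lemma is a variant of the classical splitting theorem for filtered fibre functors.

**Lemma 5.2.** *The map $hP\mapsto h\cdot\mathrm{Fil}$ is a bijection from the points of $(H/P)(A)$ lifting the base point to the $G$-filtrations over $A$ lifting $\mathrm{Fil}$. An element $\nu\in\mathfrak h\otimes A$ preserves $h\cdot\mathrm{Fil}$ if and only if $\operatorname{Ad}(h^{-1})\nu\in\mathfrak p\otimes A$.*

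*Proof.* Only surjectivity needs an argument. Let $\mathrm{Fil}_A$ lift $\mathrm{Fil}$, and let $\widetilde T\supset T$ be the diagonalisable group with character group $k$. The Rees modules $\bigoplus_{a\in k}\mathrm{Fil}_A^a(V\otimes A)$ are finite free graded $A[u]$-modules, with $u$ of degree $-1$. They define a $\widetilde T$-equivariant $G$-torsor $\mathcal E$ on $\mathbb A^1_A$.

The scheme of isomorphisms between $\mathcal E$ and the constant torsor with fibre $\mathcal E|_{u=0}$ is the spectrum of a smooth graded $A[u]$-algebra $B$. The identity at $u=0$ is a graded homomorphism $B\to A$.

A graded homomorphism $B\to A[u]/u^j$ lifts to $A[u]/u^{j+1}$ by smoothness. The degree-preserving component of the lift is again a homomorphism, because the other components take values in an ideal of square zero. In each degree the rings $A[u]/u^j$ stabilise, so we obtain a graded homomorphism $B\to A[u]$.

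Setting $u=1$ shows that $\mathrm{Fil}_A$ is split by a homomorphism $\mu:\widetilde T_A\to G_A$ extending $\theta$. It takes values in $H_A$. By rigidity of diagonalisable groups, $\mu$ is conjugate to its constant reduction by some $h\in\widehat H(A)$. That reduction splits $\mathrm{Fil}$, so $\mathrm{Fil}_A=h\cdot\mathrm{Fil}$. ∎

### 5.3. Slices

Let $T'\subset R$ be diagonalisable, and let $e,f$ be the nilpotent members of an $\mathfrak{sl}_2$-triple centralising $T'$. We allow $e=f=0$. For a finite-dimensional $R$-module $S$, let $S^{T',e}$ and $S^{T',f}$ be the kernels of $e$ and $f$ on $S^{T'}$. The representation theory of $\mathfrak{sl}_2$ gives
$$S^{T'}=S^{T',f}\oplus eS^{T'},\qquad (S^\vee)^{T',f}\xrightarrow{\sim}(S^{T',e})^\vee.\tag{5.2}$$

Let $F^\bullet$ be the lower central series of $\mathfrak f$, or a weight filtration as in §3.

**Lemma 5.3.** *Let $m\ge1$ and $n\in\mathfrak f^{T',f}+(F^m)^{T'}$. Then $e+n$ is conjugate under $\exp((F^m)^{T'})$ to an element $e+n'$ with*
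$$n'\in\mathfrak f^{T',f},\qquad n'-n\in[e,F^m]+F^{m+1}.$$

*Proof.* By (5.2) we can write $n=n_0+[e,c]$ with $n_0\in\mathfrak f^{T',f}$ and $c\in(F^m)^{T'}$. Then $\exp(\operatorname{ad}c)(e+n)\equiv e+n_0\pmod{F^{m+1}}$. Repeat with $m+1$ in place of $m$, and pass to the limit. ∎

## 6. Deformations of $(\varphi,\Gamma)$-modules

In this section we prove Theorem B. Fix a $G$-valued $(\varphi,\Gamma)$-module $x$ over $k$, and let $M:\operatorname{Rep}G\to\mathcal C$ be its $B_e$-part.

### 6.1. Construction of generators

By Proposition 5.1(1) we may apply §§2–3 with $\mathcal T_0=\mathcal C$. This defines $\mathcal G=U\rtimes R$, $\rho$, $Z$, $\mathcal S$, $E$ and $\mathfrak f$. By Proposition 5.1(2) and the last paragraph of §2, we have $H^2(\mathcal G,-)=0$. Hence $\mathfrak u$ is free, and $\mathfrak f$ is a quotient of $\mathfrak u$ with an equivariant Lie section.

For each $\tau$, choose an isomorphism between our fibre functor and the one given by $D_\tau$. This yields a homomorphism
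$$j_\tau:T\times\mathbb G_a\to\mathcal G.$$
Changing the isomorphism conjugates $j_\tau$ by an arbitrary element of $\mathcal G(k)$, independently for each $\tau$. By (P1) we may assume that $T_\tau=j_\tau(T)$ lies in $R$.

The Fontaine operator is then the sum of a nilpotent element $e_\tau\in(\operatorname{Lie}R)^{T_\tau}$ and an element of $\mathfrak u^{T_\tau}$. Let $n_\tau\in\mathfrak f^{T_\tau}$ be the image of the latter. Choose $f_\tau$ by the Jacobson–Morozov theorem in the reductive centraliser of $T_\tau$ in $R$.

We are still free to conjugate $e_\tau+n_\tau$ by $\exp(\mathfrak f^{T_\tau})$. By Lemma 5.3 we may therefore assume
$$n_\tau\in\mathfrak f^{T_\tau,f_\tau}.$$

Let us describe localisation in these terms. An extension $0\to V\to V'\to1\to0$ in $\mathcal T$ has an $R$-invariant vector $v$ lifting $1$. Its class in $H^1_\tau(V)$ is represented by the image of $v$ under the Fontaine operator. If $\mathfrak u$ acts on $V'$ through $\mathfrak f$, this image is $n_\tau v$.

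For an $R$-module $S$, (5.2) identifies $H^1_{\rm loc}(S)$ with $\bigoplus_\tau S^{T_\tau,f_\tau}$. The character $\chi$ is trivial on the image of $j_\tau$, so $H^1_{\rm loc}(\chi)=\bigoplus_\tau\chi$. By Proposition 5.1(4), we may rescale each Fontaine operator by a non-zero constant, before making the choices above, so that the image of $\mathrm{loc}_\chi$ is the kernel of the sum map. For a tuple $(s_\tau)$ in any $R$-module, put
$$\operatorname{res}((s_\tau))=\sum_\tau\mathrm{pr}_\chi(s_\tau).$$

The category of $\mathcal S$-modules is semisimple with finitely many simple objects. So the functor $H^1_{\rm loc}$ on it is represented by an $\mathcal S$-module $N$ with universal elements $y_\tau\in N^{T_\tau,f_\tau}$:
$$\operatorname{Hom}_R(N,S)\xrightarrow{\sim}H^1_{\rm loc}(S),\qquad\beta\mapsto(\beta(y_\tau))_\tau.$$
The elements $y_\tau$ generate $N$. There is a unique equivariant map $n:N\to\mathfrak f$ such that
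$$n_\tau=n(y_\tau)+n_\tau^\perp,$$
where $n_\tau^\perp$ has no component of type in $\mathcal S$. In particular $n_\tau^\perp\in[\mathfrak f,\mathfrak f]$.

Let $\bar n:N\to E=\mathfrak f^{\rm ab}$ be the linear part of $n$. Applying $\operatorname{Hom}_R(-,S)$ to $\bar n$ gives $\mathrm{loc}_S$. By Proposition 5.1(3), the kernel of $\bar n$ is a line $k\lambda$ of type $\chi$. We scale $\lambda$ so that
$$\beta(\lambda)=\operatorname{res}((\beta(y_\tau)))\quad\text{for every equivariant }\beta:N\to S.\tag{6.1}$$
This is possible because both sides vanish for simple $S\ne\chi$, while for $S=\chi$ both are non-zero linear forms killing the image of $\mathrm{loc}_\chi$.

Put $I=\operatorname{coker}\bar n$. Then
$$\operatorname{Hom}_R(I,S)=H^1_!(S)\quad\text{for every }\mathcal S\text{-module }S.$$
Write $N=N'\oplus k\lambda$, and choose an equivariant lift $\iota:I\to\mathfrak f$. The maps $\iota$ and $n|_{N'}$ identify $\mathfrak f$ with $\mathbb L(I\oplus N')$, to which we give the weights of §3. We have $n_\tau\in F^2$. Since $n(\lambda)\in[\mathfrak f,\mathfrak f]$, there is a unique antisymmetric $\omega\in(I\otimes I)^\chi$ with
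$$n(\lambda)\equiv[\omega]_\iota\pmod{F^3}.\tag{6.2}$$

Writing $\omega=\sum_i p_i\otimes p_i'$, we define the quadratic map of Theorem B:
$$q:H^1_!(\mathfrak g)=\operatorname{Hom}_R(I,\mathfrak g)\to\mathfrak g^\chi,\qquad q(z)=\sum_i[z(p_i),z(p_i')].\tag{6.3}$$

### 6.2. Non-degeneracy of the quadratic part

**Proposition 6.1.** *The tensor $\omega$ is non-degenerate.*

*Proof.* As in §4, it suffices to show that $(\psi\otimes1)\omega\ne0$ for every non-zero equivariant map $\psi:I\to S$ with $S$ simple.

Consider the $\mathcal S$-module $V=\chi\oplus(S^\vee\otimes\chi)$. Let $\mathfrak f$ act on it, with $N'$ acting by zero and $I$ acting through
$$\psi:I\to S=\operatorname{Hom}(S^\vee\otimes\chi,\chi).$$
Then $V$ is a non-split extension of $V/\chi$ by $\chi$ in $\mathcal T$. Hence $\operatorname{Hom}_{\mathcal C}(V,\chi)=\operatorname{Hom}_{\mathcal C}(V/\chi,\chi)$.

The elements $n_\tau\in F^2$ act by zero on $V$. So $H^1_{\rm loc}(V)=\operatorname{Hom}_R(N,V)$, and the map
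$$\operatorname{coker}(\mathrm{loc}_V)\to\operatorname{coker}(\mathrm{loc}_{V/\chi})$$
is surjective. By Proposition 5.1(3) both sides have the same dimension, so it is bijective. Consequently $H^1_{\rm loc}(\chi)$ lies in the image of $\mathrm{loc}_V$.

Choose $\beta:N\to\chi\subset V$ with $\beta(N')=0$ and $\beta(\lambda)\ne0$. Let $0\to V\to V'\to1\to0$ be an extension with localisation $\beta$, and let $v\in V'$ be an $R$-invariant lift of $1$.

The generators of $\mathfrak u$ with types outside $\mathcal S$ kill $V$ by construction, and they kill $v$ by equivariance. So $\mathfrak f$ acts on $V'$. The description of localisation in §6.1 gives $n(w)v=\beta(w)$ for all $w\in N$.

In particular $N'$ acts by zero on $V'$. The algebra $\mathfrak f$ strictly lowers the three-step filtration $\chi\subset V\subset V'$, so $F^3$ also acts by zero. By (6.2),
$$0\ne\beta(\lambda)=n(\lambda)v=[\omega]_\iota\,v=2\sum_i\psi(p_i)\big(\iota(p_i')v\bmod\chi\big).$$
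Hence $(\psi\otimes1)\omega\ne0$. ∎

**Remark 6.2.** The pair $(I,\omega)$, and hence $q$, is explicit up to isomorphism. The multiplicities of $I$ are given by (5.1). Any other non-degenerate antisymmetric tensor of type $\chi$ has the form $(u\otimes1)\omega=(1\otimes u)\omega$ with $u\in\operatorname{Aut}_R(I)$. It equals $(w\otimes w)\omega$ for a square root $w\in k[u]$ of $u$.

### 6.3. Removing the higher terms

The generators $N'$ cannot be changed freely, because they must remain the components of the Fontaine operators. We deal with the terms involving them by conjugation.

**Lemma 6.3.** *Let $S$ be a finite-dimensional $R$-module and let $b\in(N\otimes S)^\chi$. There are elements $c_\tau\in S^{T_\tau,e_\tau}$, all of whose components have type in $\mathcal S$, such that*
$$b=\sum_\tau\mathrm{pr}_\chi(y_\tau\otimes c_\tau).$$

*Proof.* Since $\mathcal S$ is stable under $S\mapsto S^\vee\otimes\chi$, we may assume that $S$ is an $\mathcal S$-module. A linear form on $(N\otimes S)^\chi$ is the same as an equivariant map $\beta:N\to S^\vee\otimes\chi$. Suppose that it kills all sums of the stated form. Then for each $\tau$, the element $\beta(y_\tau)\in(S^\vee\otimes\chi)^{T_\tau,f_\tau}$ is orthogonal to $S^{T_\tau,e_\tau}$. By (5.2) it vanishes. As the $y_\tau$ generate $N$, we get $\beta=0$. ∎

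**Theorem 6.4.** *After conjugating each $j_\tau$ by an element of $U^{T_\tau}(k)$ and changing $\iota$, the following hold:*

1. *$n_\tau\in\mathfrak f^{T_\tau,f_\tau}$ for all $\tau$;*
2. *$\iota$ and $n|_{N'}$ induce an isomorphism $\mathbb L(I\oplus N')\cong\mathfrak f$;*
3. *$n(\lambda)=[\omega]_\iota$.*

*Proof.* Suppose that (1) and (2) hold, and that (3) holds modulo $F^m$ for some $m\ge3$. By §6.1 this is the case for $m=3$. By Lemma 3.2(1),
$$n(\lambda)\equiv[\omega]_\iota+\mathrm{br}(a)+\mathrm{br}(b)\pmod{F^{m+1}},$$
with $a\in(I\otimes\mathfrak f_{m-1})^\chi$ and $b\in(N'\otimes\mathfrak f_{m-2})^\chi$.

We first remove $b$. Choose $c_\tau\in\mathfrak f_{m-2}^{T_\tau,e_\tau}$ for $b$ as in Lemma 6.3. Since $[c_\tau,e_\tau]=0$, $n_\tau\in F^2$ and $2(m-2)+2\ge m+1$, we have
$$\exp(\operatorname{ad}c_\tau)(e_\tau+n_\tau)\equiv e_\tau+n_\tau-[n_\tau,c_\tau]\pmod{F^{m+1}}.$$
The correction $[n_\tau,c_\tau]$ lies in $F^m$. By Lemma 5.3, a further conjugation by $\exp((F^m)^{T_\tau})$ gives an element $e_\tau+n'_\tau$ with $n'_\tau\in\mathfrak f^{T_\tau,f_\tau}$ and
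$$n'_\tau\equiv n_\tau-[n_\tau,c_\tau]\pmod{[e_\tau,F^m]+F^{m+1}}.$$
Let $n':N\to\mathfrak f$ be the corresponding map. It is congruent to $n$ modulo $F^m$.

The projection $\mathrm{pr}_\chi$ kills $[e_\tau,\mathfrak f]$, since $e_\tau$ acts by zero on $\chi$. It also kills $[n_\tau^\perp,c_\tau]$: the types of $c_\tau$ lie in $\mathcal S$, those of $n_\tau^\perp$ do not, and $\mathcal S$ is stable under $S\mapsto S^\vee\otimes\chi$. By (6.1) we get, modulo $F^{m+1}$,
$$n'(\lambda)\equiv n(\lambda)-\sum_\tau\mathrm{pr}_\chi[n(y_\tau),c_\tau]=n(\lambda)-\mathrm{br}(b)\equiv[\omega]_\iota+\mathrm{br}(a).$$

Next we remove $a$. By Proposition 6.1 and Lemma 3.2(2), there is an equivariant $\iota'\equiv\iota\pmod{F^{m-1}}$ with
$$n'(\lambda)\equiv[\omega]_{\iota'}\pmod{F^{m+1}}.$$
The new generators $\iota'$ and $n'|_{N'}$ have the same leading terms for $F^\bullet$ as the old ones. So they satisfy (2) and define the same filtration.

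This completes the inductive step. At step $m$, the changes of $\iota$ and $n_\tau$ and the logarithms of the conjugating elements all lie in $F^{m-2}$. Hence the process converges, and the limit satisfies (1)–(3). ∎

### 6.4. Proof of Theorem B

Fix $j_\tau$ and $\iota$ as in Theorem 6.4. We use the same letters for $T_\tau$, $e_\tau$, $f_\tau$ and for their images under $\rho$. By Proposition 1.3, the lattice of $x$ gives a $G$-filtration $\mathrm{Fil}_\tau$ for each $\tau$. Let $P_\tau\subset H_\tau$ be its stabiliser.

The group $Z$ lies in each $H_\tau$ and centralises $e_\tau$ and $f_\tau$. The maps $q$ and $\mathrm{pr}_\chi$ are $Z$-equivariant. So $Z$ acts on $Y$.

We first describe the deformations of $M$. We have $H_2(\mathfrak u)=0$. By Proposition 3.1 and Theorem 6.4(2), deformations of $M$ over $A$ are given, modulo $\widehat Z(A)$, by arbitrary equivariant lifts $I\oplus N'\to\mathfrak g\otimes A$ of the map defined by $d\rho$. By Theorem 6.4(3), these are the same as pairs
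$$z\in\operatorname{Hom}_R(I,\mathfrak g\otimes A),\qquad\beta\in\operatorname{Hom}_R(N,\mathfrak g\otimes A),\qquad\beta(\lambda)=q(z),$$
lifting $(d\rho\circ\iota,\ d\rho\circ n)$. Here $\beta=d\rho_A\circ n$.

By the universal property of $N$, the map $\beta$ amounts to the tuple of elements
$$\nu_\tau=e_\tau+\beta(y_\tau)\in e_\tau+\mathfrak h_\tau^{f_\tau}\otimes A.$$
We have $\mathrm{pr}_\chi(e_\tau)=0$, since $e_\tau\in[e_\tau,\mathfrak g]$. So by (6.1) the condition $\beta(\lambda)=q(z)$ reads
$$q(z)=\sum_\tau\mathrm{pr}_\chi(\nu_\tau).$$

It remains to add the lattice. The $\tau$-component over $B_{\rm dR}$ of the deformation $\rho_A$ is given by $\rho_A\circ j_\tau$. Its restriction to $T$ is constant, because $T_\tau\subset R$. The map $d\rho_A$ kills $n_\tau^\perp$, because $\mathfrak g$ is an $\mathcal S$-module. Hence its Fontaine operator is $e_\tau+d\rho_A(n_\tau)=\nu_\tau$.

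By Proposition 1.3, a deformation of $x$ above $\rho_A$ is a choice, for each $\tau$, of a $\nu_\tau$-stable $G$-filtration lifting $\mathrm{Fil}_\tau$. By Lemma 5.2, this is a point $h_\tau P_\tau\in(H_\tau/P_\tau)(A)$ lifting the base point, with $\operatorname{Ad}(h_\tau^{-1})\nu_\tau\in\mathfrak p_\tau\otimes A$.

Thus the data $(z,(\nu_\tau,h_\tau P_\tau)_\tau)$ are exactly the points of $Y(A)$ lifting the point $y$ defined by $x$. An isomorphism of deformations of $x$ is an isomorphism of deformations of $M$ respecting the filtrations, that is, an element of $\widehat Z(A)$ carrying one point of $Y(A)$ to the other. Everything is functorial in $A$, so $\mathrm{Def}_x\simeq[Y/Z]^\wedge_y$. ∎

## 7. Explicit forms of the local model

### 7.1. De Rham points

*Proof of Corollary C.* Every $R$-module $S$ is de Rham, since this property passes to subquotients, duals and tensor products. Hence $T_\tau=1$ and $e_\tau=0$, so $H_\tau=G$ and the slice is all of $\mathfrak g$.

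We also have $\dim H^0_{\rm loc}(S)=d\operatorname{rk}S$. By (5.1) it follows that $I\cong1\oplus\chi$. Choose bases $p_0,p_1$ of these lines such that $\omega=\frac12(p_0\otimes p_1-p_1\otimes p_0)$. Then $z$ is the pair $a=z(p_0)\in\mathfrak g^R$, $N=z(p_1)\in\mathfrak g^\chi$, and $q(z)=[a,N]$. ∎

The proof only uses that the simple constituents of $x[1/t]$ are de Rham. On the de Rham locus, where all $\nu_\tau$ vanish, the equation becomes $[a,N]=0$. This is the familiar local equation for Weil–Deligne parameters.

**Example 7.1.** Let $K=\mathbb Q_p$ and $G=GL_2$, and let $x$ be attached to $k\oplus k(1)$, with corresponding basis $v_0,v_1$. Write $a=\operatorname{diag}(a_0,a_1)$ and $\nu=(\nu_{ij})$, and let $v_0+sv_1$ span the Hodge line. The equations of $Y$ are
$$\nu_{10}=(a_1-a_0)N,\qquad\nu_{10}+(\nu_{11}-\nu_{00})s-\nu_{01}s^2=0.$$
Putting $w=\nu_{11}-\nu_{00}-\nu_{01}s$, we obtain the quadric $(a_1-a_0)N+sw=0$, of rank $4$ in $7$ variables. This agrees with Theorem A, where the quadric is the Tate pairing between the planes $H^1(G_K,k)$ and $H^1(G_K,k(1))$.

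### 7.2. The general linear group

Let $G=GL_n$. Write the semisimplification of $x[1/t]$ as $\bigoplus_{i\in J}S_i\otimes V_i$, with the $S_i$ simple and distinct, of rank $r_i$. Then $Z=\prod_iGL(V_i)$.

Define a partial injection $\sigma$ of $J$ by $S_{\sigma i}\cong S_i\otimes\chi$, and fix these isomorphisms. Taking determinants shows that $\sigma$ has no cycles, since $\chi$ has infinite order. We have
$$\mathfrak g^\chi=\bigoplus_i\operatorname{Hom}(V_i,V_{\sigma i}),$$
where the sum is over those $i$ for which $\sigma i$ is defined.

Put $E_{ij}=H^1_!(S_i^\vee\otimes S_j)$. By (5.1),
$$\dim E_{ij}=d\,r_ir_j-\dim\operatorname{Hom}_{G_K}(S_{i,\rm dR},S_{j,\rm dR})+\delta_{ij}+\delta_{\sigma i,j}.\tag{7.1}$$
Consider the quiver with vertex set $J$ and $\dim E_{ij}$ arrows from $i$ to $j$. After a choice of bases of the $E_{ij}$, an element $z\in H^1_!(\mathfrak g)$ is a representation $(z_\alpha)$ of this quiver on the spaces $V_i$.

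**Proposition 7.2.** *The bases can be chosen so that the following holds. Whenever $\sigma i$ is defined, there are bijections $\alpha\mapsto\alpha^*$ from the arrows $i\to j$ to the arrows $j\to\sigma i$. The equation $q(z)=\sum_\tau\mathrm{pr}_\chi(\nu_\tau)$ is the system, indexed by these $i$,*
$$\sum_{j}\sum_{\alpha:i\to j}z_{\alpha^*}z_\alpha=\sum_\tau\operatorname{tr}_{S_i}(\nu_{\tau;\sigma i,i})\quad\text{in }\operatorname{Hom}(V_i,V_{\sigma i}).\tag{7.2}$$
*Here $\nu_{\tau;\sigma i,i}:S_i\otimes V_i\to S_i\otimes V_{\sigma i}$ is the indicated block of $\nu_\tau$, and $\operatorname{tr}_{S_i}$ is the partial trace.*

*Proof.* The partial traces of these blocks are unchanged by $\mathrm{pr}_\chi$, and together they are injective on $\mathfrak g^\chi$. We have $q(z)=2\sum_l z(p_l)z(p_l')$. Its partial trace is computed by the pairings
$$E_{j,\sigma i}\times E_{ij}\to k,\qquad(\psi,\psi')\mapsto2\sum_l\operatorname{tr}\big(\psi(p_l)\psi'(p_l')\big).$$
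These pairings are perfect by Proposition 6.1, because the trace identifies $S_j^\vee\otimes S_{\sigma i}$ with $(S_i^\vee\otimes S_j)^\vee\otimes\chi$.

The partial injection $(i,j)\mapsto(j,\sigma i)$ of $J\times J$ has no cycles, since $\sigma$ has none. So $J\times J$ is a disjoint union of chains. Choose any basis at the start of each chain, and successive dual bases along it. ∎

*Proof of Corollary D.* For each $\tau$, choose graded Jordan bases of the spaces $S_i$ adapted to the $\mathfrak{sl}_2$-triple and compatible with $\sigma$. In these bases the slices, the flag varieties $H_\tau/P_\tau$, the action of $Z$ and the equations of $Y$ are defined over $\mathbb Q$.

By (7.1) and (7.2), the resulting stack $[Y/Z]$ depends only on the following data:

- the set $J$, the map $\sigma$ and the dimensions of the $V_i$;
- for each $\tau$, the Jordan types of $e_\tau$ on the graded pieces of the $S_i$, up to relabelling the degrees;
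- the types of the flags.

For fixed $n$ and $d$ there are finitely many possibilities, and none involves $p$. ∎

## References

[Ber] L. Berger, *Construction de $(\varphi,\Gamma)$-modules : représentations $p$-adiques et $B$-paires*, Algebra Number Theory 2 (2008).

[BIP] G. Böckle, A. Iyengar, V. Paškūnas, *On local Galois deformation rings*, Forum Math. Pi 11 (2023).

[BD] C. Breuil, Y. Ding, *Bernstein eigenvarieties*, arXiv:2109.06696.

[BHS] C. Breuil, E. Hellmann, B. Schraen, *A local model for the trianguline variety and applications*, Publ. Math. IHÉS 130 (2019).

[CMQ] A. Conti, M. Moakher, J. Quast, *The trianguline variety for reductive groups*, arXiv:2607.02215.

[EGH] M. Emerton, T. Gee, E. Hellmann, *An introduction to the categorical $p$-adic Langlands program*, arXiv:2210.01404.

[Fon1] J.-M. Fontaine, *Arithmétique des représentations galoisiennes $p$-adiques*, Astérisque 295 (2004).

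[Fon2] J.-M. Fontaine, *Almost $C_p$ Galois representations and vector bundles*, Tunisian J. Math. 2 (2020).

[Fru] M. Fruttidoro, *Non-regular trianguline representations*, arXiv preprint (2023).

[GM] W. Goldman, J. Millson, *The deformation theory of representations of fundamental groups of compact Kähler manifolds*, Publ. Math. IHÉS 67 (1988).

[Hai] R. Hain, *Infinitesimal presentations of the Torelli groups*, J. Amer. Math. Soc. 10 (1997).

[HaM] R. Hain, M. Matsumoto, *Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbb P^1-\{0,1,\infty\}$*, Compositio Math. 139 (2003).

[He] Y. He, *Companion points and locally analytic socle conjecture for Steinberg case*, arXiv:2401.13242.

[HoM] G. Hochschild, G. D. Mostow, *Pro-affine algebraic groups*, Amer. J. Math. 91 (1969).

[Lab] J. Labute, *Classification of Demushkin groups*, Canad. J. Math. 19 (1967).

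[Liu] R. Liu, *Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring*, Int. Math. Res. Not. (2008).

[Mik] Y. Mikami, *Geometric properties of the analytic Emerton–Gee stack*, arXiv:2610.38115.

[Nak1] K. Nakamura, *Classification of two-dimensional split trianguline representations of $p$-adic fields*, Compositio Math. 145 (2009).

[Nak2] K. Nakamura, *Deformations of trianguline $B$-pairs and Zariski density of two dimensional crystalline representations*, J. Math. Sci. Univ. Tokyo 20 (2013).

[Pri] J. P. Pridham, *The deformation theory of representations of the fundamental group of a smooth variety*, arXiv:math/0401344.

[WE] C. Wang-Erickson, *Presentations of non-commutative deformation rings via $A_\infty$-algebras and applications to deformations of Galois representations and pseudorepresentations*, arXiv:1809.02484.

[Wu1] Z. Wu, *Local models for the trianguline variety and partially classical families*, arXiv:2103.03823.

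[Wu2] Z. Wu, PhD thesis, Université Paris-Saclay (2022), HAL tel-04116114.

[Wu3] Z. Wu, *Geometric translations of $(\varphi,\Gamma)$-modules for $GL_2(\mathbb Q_p)$*, arXiv:2405.16637.
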